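# Gaussian fluctuations of distances in Eulerian triangulations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the fluctuations of first-passage percolation on large planar Eulerian triangulations with $n$ black faces. The passage time between two random vertices differs from a constant multiple of their oriented distance by a non-degenerate, asymptotically Gaussian term of order $n^{1/8}$. For all pairs of vertices simultaneously, this difference is at most the square root of their distance, up to a factor $n^{\varepsilon}$. The results hold for i.i.d. edge lengths bounded away from $0$ and $\infty$, for the graph distance, and for the Riemannian metric. The proof is a renormalization argument on the layer decomposition.

## 1 Introduction

### 1.1 Context

A large random planar map carries many natural metrics, and at first order they are all expected to be proportional. Curien and Le Gall [CLG] proved this for first-passage percolation and for the dual distance on triangulations, using Krikun's **layer decomposition** [Kri]. Their theorem was extended to quadrangulations and general maps [Leh], and to simple triangulations [AFL].

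For Eulerian triangulations, such a statement is the key to the scaling limit itself. The bijection with labeled trees only records an **oriented distance** $\vec d$. Carrance [Car] showed that the graph distance and the Riemannian metric are proportional to $\vec d$ up to an error $o(n^{1/4})$, and deduced convergence to the Brownian map.

These theorems are laws of large numbers, obtained by subadditivity. They leave open the central question of first-passage percolation: what are the size and the law of the fluctuations? On $\mathbb Z^2$, passage times over a distance $r$ are conjectured to have non-Gaussian fluctuations of order $r^{1/3}$, and the best general upper bound is $\sqrt{r/\log r}$ [BKS]. A central limit theorem is known in thin cylinders [CD], and the variance is linear in hyperbolic groups [BM]. On random maps, exponential weights on the dual can be studied exactly by peeling (see [Kam]). To our knowledge, no fluctuation theorem is known for general weights, or for a metric determined by the map.

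We answer the question for Eulerian triangulations: the fluctuation exponent is $1/2$ and the limit is Gaussian. Concentration inequalities for the weights cannot give this, since they do not see the randomness of the map. For the graph distance and the Riemannian metric, there is no other randomness.

### 1.2 Outline

Let $\mathcal T_n$ be a uniform rooted planar Eulerian triangulation with $n$ black faces. Let $\rho_n$ be its root vertex and $o_n$ a uniform vertex. The edges are oriented clockwise around black faces, and $\vec d(x,y)$ is the minimal length of an oriented path from $x$ to $y$. Throughout, $D$ is one of the following metrics.

- The **first-passage metric** for i.i.d. edge lengths whose law is supported in $[\kappa,1]$, where $\kappa>0$ is the minimum of the support. The case $\kappa=1$ is the graph distance.
- The **Riemannian metric** obtained by gluing unit equilateral triangles. We then set $\kappa=1$.

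An event holds *with overwhelming probability* (w.o.p.) if it fails with probability $O(n^{-A})$ for every $A$.

**Theorem 1.1.** *There exists $\mathbf c\in[\kappa/\sqrt3,1]$ such that, for every $\varepsilon>0$, w.o.p. all vertices $x,y$ of $\mathcal T_n$ satisfy*
$$|D(x,y)-\mathbf c\,\vec d(x,y)|\le n^{\varepsilon}\sqrt{\vec d(x,y)}.$$

**Theorem 1.2.** *There exists $\sigma\in(0,\infty)$ such that*
$$\left(n^{-1/4}\vec d(o_n,\rho_n),\ \frac{D(o_n,\rho_n)-\mathbf c\,\vec d(o_n,\rho_n)}{\sqrt{\vec d(o_n,\rho_n)}}\right)\xrightarrow[n\to\infty]{(d)}(\mathcal R,\ \sigma\mathcal N),$$
*where $\mathcal N$ is a standard Gaussian variable independent of $\mathcal R$.*

Up to normalization, $\mathcal R$ is the distance between two typical points of the Brownian map. The two theorems give $\sup|D-\mathbf c\,\vec d\,|=n^{1/8+o(1)}$ in probability, where [Car] gives $o(n^{1/4})$ for the graph and Riemannian metrics.

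Let us sketch the proof. Section 2 recalls the layer decomposition, in which the geodesics for $\vec d$ form a system of coalescing lines. In Section 3, we show that a nearly optimal path which starts close to a line keeps returning to it, so that passage times along a line are almost additive. In Section 4, we use the geodesics of the Brownian map to show that nearly optimal paths follow only a few lines. These two facts yield a contraction from one scale to the next, which proves Theorem 1.1 in Section 5. Section 6 shows that the variance grows linearly. Section 7 proves Theorem 1.2 by rotating the layers of $\mathcal T_n$ independently.

Several ideas come from earlier work. The law of large numbers in Section 4 follows [CLG], and the barriers of Section 2 are the blocks of [CHN]. Deducing rates from approximate additivity goes back to [Kes, Ale]. Comparing with a scale-dependent slope is standard in quantitative homogenization [AKM]. Our lower bound on the variance is in the spirit of [NP].

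We write $C$ for constants that may change from line to line, and we omit integer parts.

## 2 Skeleton decomposition

### 2.1 The lower half-plane

We recall the half-plane triangulation $\mathcal L$ of [Car, §5–6], with levels $k\ge0$ counted downwards. A **module** is a quadrilateral made of a black and a white triangle. Their common edge, the *inner edge*, joins the top vertex of the module to its bottom vertex.

Let $(\zeta_{i,k},M_{i,k})$, for $i\in\mathbb Z$ and $k\ge0$, be i.i.d. Here $M$ is an Eulerian triangulation with an alternating semi-simple boundary of length $2(\zeta+1)$, and
$$\mathbb P(\zeta=j,\ M=\mathsf m)=\tfrac18\,4^{1-j}\,8^{-N(\mathsf m)},\tag{1}$$
where $N$ counts black triangles. Define $\Psi_k(0)=0$ and $\Psi_k(i+1)-\Psi_k(i)=\zeta_{i,k}$.

The module $(i,k)$ has the **sites** $(i,k)$ and $(i+1,k)$ as left and right vertices, and the site $(\Psi_k(i+1),k+1)$ as bottom vertex. Its children are the modules $(j,k+1)$ with $\Psi_k(i)\le j<\Psi_k(i+1)$. The **slot** enclosed by this module, its left neighbor and its children is filled with $M_{i,k}$. Semi-simplicity means that the filling may identify the site $(i,k)$ and the top vertices of the children with one another.

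Following the edges from $(i,k)$ to $(\Psi_k(i),k+1)$ gives the **line** from a site, called a leftmost mirror geodesic in [Car]. The **axis** is the line $\gamma_k=(0,k)$. The **cone** of an interval of sites is the region between the lines from its endpoints.

The modules form critical Galton–Watson trees. By [Car, §5.2], the generation sizes $Z_k$ of one tree satisfy
$$\mathbb E[x^{Z_k}]=1-\frac{3}{\big(\sqrt{(4-x)/(1-x)}+k\big)^2-1}.$$
Hence $\mathbb P(Z_k>0)\sim3k^{-2}$. Given survival, $Z_k/k^2$ converges to a law with unbounded support. Expanding at $x=1$ gives $\mathbb P(Z_k>y)\le Cky^{-3/2}$. Together with the von Bahr–Esseen inequality, this yields
$$\mathbb E Z_k^{5/4}\le Ck^{1/2},\qquad\text{and}\qquad \|Z_k\|_{5/4}\le Cz\ \text{ for a forest of } z\ge k^2 \text{ trees}.\tag{2}$$

### 2.2 Passage times

We view $\mathcal L$ as a surface made of equilateral triangles. **Level $k$** is the curve joining consecutive sites $(i,k)$ through the midpoints of the inner edges. The **slab** $[a,b]$ is the region between levels $a$ and $b$.

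The length $|\pi|$ of a path is its Euclidean length in the Riemannian case. In the first-passage case, paths follow edges, and $|\pi|$ is their passage time. We give length $\kappa/2$ to the upper half of an inner edge and the rest of its weight to the lower half. The weights of a slot and of the inner edge are included in the data of the corresponding module. Disjoint slabs are then independent.

An oriented distance takes three consecutive values on each triangle, so its affine extension is $2$-Lipschitz. Therefore
$$\kappa\,\vec d/2\le D\le\vec d,$$
and crossing $k$ levels costs at least $\kappa k/2$. A path can only visit a level at distance at most $2$ from the neighboring sites.

From now on, paths have their endpoints on levels. If a path goes down from level $a$ to level $b$, its **crossing** of $[a,b]$ is the portion between its last visit to $a$ and its first visit to $b$, the former being taken before the latter.

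For a site $x$ of level $a$, let $P(x,b)$ be the distance, within $[a,b]$, from $x$ to the site of level $b$ on its line. Set $P_m=P(\gamma_0,m)$. Let $T_m^w$ be the minimal length of a path in $[0,m]$ from the interval $[-w,w]$ of level $0$ to level $m$.

An **$m$-barrier** is a family of consecutive trees with the following property: within its first $2m$ levels, no curve of Euclidean length at most $4m/\kappa$ in its cone joins the two boundary lines. By [Car, §7.1], for some $K$ and all $r$, we have $\vec d((0,0),(j,0))\ge r$ for all $|j|\ge Kr^2$ with probability at least $1/2$. Since one can climb back along lines, it follows that, for some constant $b_0$,
$$\mathbb P(b_0m^2\text{ consecutive trees form an }m\text{-barrier})\ge1/2.\tag{3}$$

### 2.3 Finite triangulations

Let $\tau$ be the tree of the module $(0,0)$, with its slots. Let $|\tau|$ be its number of black triangles, and $r=\min\{k:Z_k=0\}$. The two lines bounding $\tau$ meet at a site $o$ of level $r$.

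Glue these two lines together, and glue the two upper edges of the root module. We obtain a sphere, in which level $k$ is a cycle of $Z_k$ modules whose sites satisfy $\vec d(o,\cdot)=r-k$. Set $\rho=\gamma_0$.

Now collapse the root module onto an edge. This changes distances by $O(1)$, which we ignore. The result is an Eulerian triangulation with $|\tau|-1$ black faces, pointed at $o$, with a marked edge along which $\vec d(o,\cdot)$ increases. This is the skeleton decomposition of [Car, §5.1], with a bottom cycle reduced to $o$. In particular $\tau$ can be read from the oriented distances, so the correspondence is injective.

By (1), each $\tau$ has probability $4\cdot8^{-|\tau|}$. By the Bouttier–Di Francesco–Guitter bijection [Car, §2.2], there are $2^n\mathrm{Cat}(n)$ marked triangulations with $n$ black faces. As $\sum_n4\cdot8^{-n-1}2^n\mathrm{Cat}(n)=1$, the correspondence is bijective, and
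$$\mathbb P(|\tau|=n+1)\sim n^{-3/2}/(2\sqrt\pi).\tag{4}$$
Each black face has two increasing edges. Thus, **given $|\tau|=n+1$, we obtain $(\mathcal T_n,o_n)$, with $\rho$ in the same black face as $\rho_n$.**

We will use the following known facts.

**(F1)** The labels of the tree coding $\mathcal T_n$ satisfy $\mathbb E|L(i)-L(j)|^p\le C_p|i-j|^{p/4}$ along the contour (see [LGM]). Hence all moments of $n^{-1/4}\mathrm{diam}(\mathcal T_n)$ are bounded. Also, for $\ell\le n^{1/4}$ and $\varepsilon>0$, w.o.p. the ball of radius $\ell$ around $o_n$ contains at least $n^{-\varepsilon}\ell^4$ black faces. The proportion of faces in the ball of radius $\alpha n^{1/4}$ is bounded below in probability [Car, §4.1].

**(F2)** The function $n^{-1/4}\vec d$ converges in law, uniformly along the contour, to a multiple of the metric of the Brownian map [Car, §3]. The vertex $o_n$ converges to its distinguished point $x_*$, and $\rho_n$ to a typical point. Almost surely, a typical point is joined to $x_*$ by a unique geodesic, and so is every interior point of every geodesic to $x_*$ [LG].

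**(F3)** A forest of $z$ trees has total size $N$ with probability at most $CzN^{-3/2}$. This follows from (4), Gnedenko's local limit theorem and the local large deviation theorem of [Don].

## 3 Direct paths

Fix a **slope** $\nu\in[\kappa/2,1]$. The **excess** of a path $\pi$ from level $a$ to level $b$ is $|\pi|-\nu(b-a)$. A path is **$s$-direct** if all its subpaths have excess at most $s$. It has **deficit** at most $s$ if all its subpaths have excess at least $-s$.

A path with excess at most $s$ and deficit at most $s'$ is $(s+2s')$-direct. An $s$-direct path never rises more than $2s/\kappa$ levels above a level it has visited.

Let $\mathcal C_m$ be the cone of $[-m^2,m^2]$ in the slab $[0,m]$. The **error** $E_m(\nu)$ is the smallest $e\ge0$ such that:

- every path in $[0,m]$ that has length at most $2m$ and meets $\mathcal C_m$ has deficit at most $e$;
- $P(x,b)\le\nu(b-a)+e$ for every site $x\in\mathcal C_m$ of level $a$ and every $a\le b\le m$.

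The error is nondecreasing in $m$, at most $m$, and $m$-Lipschitz in $\nu$. Moreover $|P_m-\nu m|\le E_m(\nu)$.

The first lemma rests on the fact that a length $s$ only buys a horizontal displacement of order $s^2$.

**Lemma 3.1.** *Let $s,h,w,k\ge1$.*

*(i) Outside an event of probability $C(s/h+w/k^2)$, there is an interval $I\subset[-h^2,h^2]$ of level $k$ with two properties. The lines from its sites all meet the axis by level $k+h$. Every $s$-direct path starting from the interval $[-w,w]$ of level $0$ visits level $k$ only in $I$.*

*(ii) If $k\ge3s/\kappa$, then outside an event of probability $Cs^2/w$, no path of length at most $s$ joins $\gamma_k$ to a point of level $k$ outside $[-w,w]$.*

*Proof.* We may assume $h\ge s$, and we treat the right side only. Set $q=\lceil3s/\kappa\rceil$, and let $\Lambda_{-1}$ be the line from $(w,0)$. For $j\ge0$, start at level $jq$ from the position of $\Lambda_{j-1}$. Reveal batches of $b_0q^2$ entire trees to its right until one of them is a $q$-barrier, and let $\Lambda_j$ be the right boundary of that batch. The trees revealed at step $j$ form the $j$-th *group*.

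Each step reveals fresh i.i.d. trees. By (3) and Wald's identity, a group has on average at most $Cs^2$ descendants at any given depth. It contains a tree of height at least $t$ with probability at most $Cs^2/t^2$.

Consider the portion of an $s$-direct path between its first visits to levels $(j+1)q$ and $(j+2)q$. It has length at most $2q$ and stays in $[jq,(j+2)q]$. By induction, it stays to the left of $\Lambda_j$; the initial portion is handled by $\Lambda_0$. So the path visits level $k$ only to the left of $\Lambda_{\lfloor k/q\rfloor}$.

The initial $w$ trees die before level $k$, except with probability $Cw/k^2$. So do the groups born above level $k-h$, except with probability $\sum_{i\ge0}Cs^2/(h+iq)^2\le Cs/h$. The remaining groups have on average at most $Csh$ modules at level $k$, and they die by level $k+h$ except with probability $Cs/h$. Markov's inequality gives (i).

For (ii), use a single group born at level $k-q$ next to the axis. ∎

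**Remark 3.2.** This proof also works below any level of the sphere built from $\tau$. The only difference is that the revealed trees may exhaust a level, in which case we complete it with independent trees. If this happens and $\tau$ survives for $k'$ levels beyond $k$, then a revealed tree has height at least $k'$. On this survival event, the lemma therefore holds with an additional error $C(w+sk+s^2)/k'^2$ in (i), and $Cs^2/k'^2$ in (ii).

**Lemma 3.3.** *Let $1\le s'\le s$ and $h\ge1$. Outside an event of probability*
$$C\left(\frac{w}{L^2}+\frac{s'}{h}+\frac{s}{\sqrt{s'L}}\right),\tag{5}$$
*the following holds. Every $s$-direct path from $[-w,w]$ to level $L$ with deficit at most $s'$ contains a point of some level $k\le L$ that is joined to $\gamma_k$, within $[k,k+h]$, by a path of length at most $2h+2$.*

*Proof.* We may assume that (5) is small. Divide $[L/2,L]$ into $J=\lceil8s/s'\rceil$ slabs of height $\ell=L/(2J)$. If $i$ of the corresponding crossings have excess larger than $2s'$, then $2is'-(i+1)s'\le s$, so that $i\le J/4$. The other crossings are $4s'$-direct.

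Call a slab $[a,a+\ell]$ *good* if Lemma 3.1(i) applies twice:

- in $\mathcal L$, with parameters $(s,\sqrt{s\ell},w,a)$;
- below level $a$, with parameters $(4s',h,s\ell,\ell)$.

A given slab fails to be good with probability at most $C(\sqrt{s/\ell}+w/L^2+s'/h)$, which is of order (5). By Markov's inequality, we may assume that half of the slabs are good.

Some good slab then has a $4s'$-direct crossing. This crossing starts within $s\ell$ sites of the axis, so it ends next to a site whose line meets the axis within $h$ levels. Go down this line, and climb back along the axis. ∎

**Lemma 3.4.** *Let $1\le s'\le s$ and $1\le h\le L\le m/2$. Then $\mathbb P(P_m-T_m^w>4s'+2h+4)$ is at most (5), plus $\mathbb P(E_m(\nu)>s)+2\,\mathbb P(E_L(\nu)>s')$.*

*Proof.* We may assume $w\le L^2$ and $3s\le L$. Suppose that $E_m\le s$, that $E_L\le s'$, and that the copy of $E_L$ below $\gamma_{m-L}$ is at most $s'$. A path $\pi$ achieving $T^w_m$ is then $3s$-direct. Up to its first visit to level $L$, it has deficit at most $s'$.

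Lemma 3.3 provides a point $z$ of this initial portion, on some level $k$. The part of $\pi$ before $z$ has length at least $\nu k-s'$. Replace it with a path from $\gamma_0$ through $\gamma_k$, of length at most $\nu k+s'+2h+2$.

By Lemma 3.1(i) with $h=L$, the crossing of $[m-L,m]$ starts in $[-L^2,L^2]$, next to a site whose line passes through $\gamma_m$. This crossing has length at least $\nu L-s'$. Replace it with a path ending at $\gamma_m$, of length at most $\nu L+s'+2$. We have built a path from $\gamma_0$ to $\gamma_m$ with the required length. ∎

## 4 Consequences of the convergence to the Brownian map

We first prove the law of large numbers in the form we need, since [Car] does not treat random weights.

**Lemma 4.1.** *There exists $\mathbf c\in[\kappa/2,1]$ such that $E_n(\mathbf c)/n\to0$ in probability.*

*Proof.* The variable $T^0_{a+b}$ is at most $T^0_a+2$ plus an independent copy of $T^0_b$. Hence $\mathbb ET^0_n/n$ has a limit $\mathbf c$. The weak law of large numbers controls the upper deviations, so $T_n^0/n\to\mathbf c$ in probability.

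Fix $\varepsilon>0$. By (3), the paths involved in $E_n$ stay in the cone of $[-\lambda n^2,\lambda n^2]$, outside an event of probability $Ce^{-\lambda/C}$. On each level in $\varepsilon n\mathbb N$, mark the sites of this cone at spacing $\eta n^2$. Two trees of height at least $\varepsilon n$ lie between given consecutive marks with probability at most $C\eta^2\varepsilon^{-4}$.

Thus, for $\eta$ small, with high probability the line from each site of these levels meets the line from an adjacent mark within $\varepsilon n$ steps. The number of marks is tight, and each sees a fresh half-plane below it. The convergence of $T_n^0/n$, applied at the marks, shows that all deficits are at most $C\varepsilon n$.

In particular, a path achieving $T_n^0$ is $o(n)$-direct. By Lemma 3.1(i), it can be continued to $\gamma_{n+\varepsilon n}$ at cost $\varepsilon n+2$. So $P_n/n\to\mathbf c$ in probability. Applying this at the marks gives the upper bound on $P(x,b)$. ∎

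We write $E_m=E_m(\mathbf c)$. Unless specified, the slope is now $\mathbf c$.

**Lemma 4.2.** *Condition on the first $k$ layers of $\tau$, and suppose that $Z_k=z\ge\Lambda m^2$. Outside an event of probability $Ce^{-\Lambda/C}$, every crossing of $[k,k+m]$ has length at least $\mathbf cm-X$, and $P(\gamma_k,k+m)\le\mathbf cm+X$. Here $X$ is the maximum of at most $Cz/m^2$ variables distributed as $E_m$.*

*Proof.* By (3), we may assume that each quarter of level $k$ contains an $m$-barrier. Cutting along the line from position $0$, or from position $z/2$, gives two forests. Each can be completed into a copy of $\mathcal L$. Every site is in the middle half of one of them, and the barriers keep paths of length at most $2m$ from that site away from the cut. ∎

**Lemma 4.3.** *Condition $\tau$ on $r\ge n$.*

*(a) We have $\sup_{x,y}|D(x,y)-\mathbf c\,\vec d(x,y)|=o(n)$ in probability.*

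*Moreover, for every $\varepsilon>0$ there exists $\eta>0$ such that, for $n$ large, the following hold with probability at least $1-\varepsilon$.*

*(b) Let $x,y,z$ lie on levels $a,k,k'$, with $a+\varepsilon n\le k\le k'$ and $D(x,y)+D(y,z)\le\mathbf c(k'-a)+\eta n$. Then $z$ is within distance $\varepsilon n$ of the site of level $k'$ on the line from a site next to $y$.*

*(c) If $z$ lies on level $k$ and $D(\rho,z)+D(z,o)\le\mathbf cr+\eta n$, then $D(z,\gamma_k)\le\varepsilon n$.*

*Proof.* We start with the pair $(\rho,o)$. Condition on $r\ge\delta n$, and cut the levels below $\delta n$ into slabs of height $m=\eta n$. The variables $r/n$ and $\max_{k\ge\delta n}Z_k/n^2$ are tight.

Call a slab *thin* if it starts with fewer than $m^2/\eta$ modules. After a thin slab, the tree dies within $\eta^{-1/2}$ slabs with probability bounded below. So the thin slabs have total height $O(\sqrt\eta\,n)$ in probability. Lemmas 4.1 and 4.2 apply to the other slabs. Letting $n\to\infty$, then $\eta\to0$, then $\delta\to0$, we find that $D(\rho,o)-\mathbf cr=o(n)$ in probability given $r\ge\delta_0n$, for any $\delta_0>0$.

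By (4) and (F1), $|\tau|/n^4$ is tight in $(0,\infty)$ given $r\ge n$. By (F2), $r/n$ is tight in $(0,\infty)$ given $\delta n^4\le|\tau|\le n^4/\delta$. All these events have probability of order $n^{-2}$, so we may work under the latter conditioning.

The vertex $o$ and the marked face are then uniform, and a large number of independent samples of each is $\varepsilon n$-dense with high probability. This gives (a).

If (b) failed, (a), (F2) and compactness would give an interior point of a geodesic to $x_*$ with two distinct geodesics to $x_*$. If (c) failed, a typical point would have two such geodesics. Both contradict (F2). ∎

Let us also bound $\mathbf c$ from below. On each triangle, $\vec d(x,\cdot)+\vec d(\cdot,x)$ takes at most two values, which differ by $3$. Its affine extension is thus $2\sqrt3$-Lipschitz, so $\vec d(x,y)+\vec d(y,x)\le2\sqrt3\,D(x,y)/\kappa$. By (a),
$$\mathbf c\ge\kappa/\sqrt3.\tag{6}$$

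**Corollary 4.4.** *For all $\lambda,\varepsilon>0$ there exists $\eta>0$ such that, for $n$ large, the following holds in $\mathcal L$ with probability at least $1-\varepsilon$. Let $\pi$ be a crossing of $[a,b]\subset[0,n]$ in the cone of $[-\lambda n^2,\lambda n^2]$, with excess at most $\eta n$. Let $a+\varepsilon n\le k\le k'\le b$, and let $y$ be a site next to its first visit to level $k$. Then all later visits of $\pi$ to level $k'$ are within distance $\varepsilon n$ of the site of that level on the line from $y$.*

*Proof.* By Lemma 4.1, we may assume that all subpaths of $\pi$ have excess at most $2\eta n$. Choose $\lambda'$ so that, with high probability, barriers separate this cone from the boundary of the cone of $[-\lambda'n^2,\lambda'n^2]$.

Given $r\ge n$, we have $Z_n\ge(2\lambda'+1)n^2$ with probability bounded below. On this event, the first $2\lambda'n^2$ trees of generation $n$ form a copy of the larger cone. Independently, the other trees survive for $3n$ levels with probability bounded below.

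The barriers ensure that short paths from the smaller cone are the same in $\mathcal L$ and in the sphere. So if the conclusion failed with probability bounded below for every $\eta$, so would Lemma 4.3(b). ∎

## 5 Concentration of distances

### 5.1 Renormalization in the half-plane

Set $F(t)=\exp(-\log^2t)$ for $t\ge1$.

**Proposition 5.1.** *For every $\chi>1/2$ there exists $A$ such that $\mathbb P(E_m>Atm^\chi)\le F(t)$ for all $m,t\ge1$.*

*Proof.* Write $\chi=\frac12+3\delta$ with $\delta$ small. Let $[X]$ be the smallest $e$ such that $\mathbb P(X>te)\le F(t)$ for all $t\ge1$. Then $\|X\|_p\le C_p[X]$ for $X\ge0$, and $[X+a]\le[X]+a$ for constants $a\ge0$.

Fix a large integer $K$, depending only on $\delta$. For $m$ a power of $K$, set
$$c_m=\mathbb EP_m/m,\qquad e_m=[E_m(c_m)].$$
By Lemma 4.1, $c_m\to\mathbf c$ and $e_m=o(m)$. Since $|P_m-\nu m|\le E_m(\nu)$, we also have
$$|c_{Km}-c_m|\le Ce_{Km}/m.\tag{7}$$
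By (7) and the monotonicity of $E_m$, it suffices to prove that $e_m/m^\chi$ is bounded.

Suppose it is not. We let $n=Km$ tend to infinity along the record times of this sequence. Set $A=e_n/n^\chi$ and $u=Am^\chi$. Then $e_\ell\le A\ell^\chi$ for all powers $\ell\le n$ of $K$, and $1\ll u\ll m$. We will show that, for $n$ large,
$$\mathbb P\big(E_n(c_m)>K^{1/2+2\delta}tu\big)\le F(t)\qquad\text{for all }t\ge1.\tag{8}$$
As $n|c_n-c_m|\le\mathbb EE_n(c_m)$, this gives $e_n\le CK^{1/2+2\delta}u<K^\chi u=e_n$, a contradiction. In the rest of the proof, the slope is $c_m$.

**Step 1: windows.** Fix $t$, and take $\lambda=C(1+\log^2t)$. By (3), outside an event of probability $F(t)/10$, the paths involved in $E_n$ stay in the cone $\mathcal C$ of $[-\lambda n^2,\lambda n^2]$.

For $0\le j<K$, cover the section of $\mathcal C$ at level $jm$ with $N_j$ intervals of $2m^2$ sites. The number $N_j$ depends only on the layers above, and $\|N_j\|_{5/4}\le C\lambda K^2$ by (2). Below each interval we see a copy of $E_m(c_m)$ which is independent of those layers. Let $X_j$ be the maximum of these copies.

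Cutting paths and lines into crossings of the slabs $[jm,(j+1)m]$ gives $E_n(c_m)\le\sum_jX_j$. Moreover, for $K$ large and all $t\ge1$,
$$\mathbb P\big(\max_jX_j>K^\delta tu\big)\le C\lambda K^3F(K^\delta t)\le F(t)/10.\tag{9}$$

**Step 2: the case $t\ge K^{100}$.** Set $v=K^{-1/2}tu/2$ and $p=F(K^{-1/2}t/2)$. For $j<j'$, conditioning on the layers above $j'm$ and using Hölder's inequality,
$$\mathbb P(X_j>v,\ X_{j'}>v)\le p\,\mathbb E[N_{j'};X_j>v]\le p\,\|N_{j'}\|_{5/4}\,(p\,\mathbb EN_j)^{1/5}.$$
Here $p^{6/5}\le F(t)^{1.1}$, so the sum over $j,j'$ is at most $F(t)/10$. Outside this event and that of (9), we have $\sum_jX_j\le K^\delta tu+Kv$. This proves (8) in this range.

**Step 3: the cost of following a line.** We claim that, for every $\theta>0$, there exists $\varepsilon'>0$ such that
$$\limsup\ \mathbb P\big(P_m-T_m^{\varepsilon'm^2}>u/K\big)\le\theta.\tag{10}$$
By (7), $\mathbb EE_L(c_m)\le C_KAL^\chi$ for $L=m/K^i$. Apply Lemma 3.4 with
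$$s=Bu,\qquad s'=BAL^\chi,\qquad h=Bs',\qquad w=\varepsilon'm^2.$$
The bound on $P_m-T^w_m$ is $CB^2K^{-i\chi}u$. It fails with probability at most $C_K/B+C\varepsilon'K^{2i}+o(1)$, because $u=o(m)$. Choose $B$, then $i$, then $\varepsilon'$.

**Step 4: the case $t\le K^{100}$.** Now $\lambda$ is bounded in terms of $K$. Let $\mathcal V_i$ be the set of sites of level $im$ lying on lines from the section of $\mathcal C$ at level $(i-1)m$. It depends only on the layers above $im$, and $\mathbb E|\mathcal V_i|\le C\lambda K^2$. For $x\in\mathcal V_i$ and $j\ge i$, let $x_j$ be the site of level $jm$ on the line from $x$.

Choose $\varepsilon'$ by (10), then $\varepsilon$ small by Lemma 3.1(ii), and apply Corollary 4.4. Outside an event of probability $F(K^{100})/10$, for $n$ large, the conclusion of that corollary holds, and for all $x\in\mathcal V_i$ and $i<j<K$:

- the points of level $jm$ within distance $\varepsilon n$ of $x_j$ are within $\varepsilon'm^2$ sites of it;
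- every crossing of $[jm,(j+1)m]$ starting within $\varepsilon'm^2$ sites of $x_j$ has length at least $P(x_j,(j+1)m)-u/K$.

Consider a crossing of some $[a,b]$ with negative excess. Since $c_m\to\mathbf c$, Corollary 4.4 applies to it. Apart from at most five slabs, it therefore follows a single line from some $\mathcal V_i$, in the sense of the two items above. Also, every line in $\mathcal C$ passes through some $\mathcal V_i$ within two slabs. Hence
$$E_n(c_m)\le S+u+5\max_jX_j,\qquad S=\max_{i,\ x\in\mathcal V_i}\ \max_{i\le j_1\le j_2}\Big|\sum_{j=j_1}^{j_2}\big(P(x_j,(j+1)m)-c_mm\big)\Big|.$$

For given $i$ and $x$, the summands are i.i.d. and centered, with $L^p$ norms at most $C_pu$. Outside the event of (9), they are bounded by $K^\delta tu$. Truncating at this value shifts the mean of a sum by at most $Cu$. By Hoeffding's inequality,
$$\mathbb P\big(S>\tfrac12K^{1/2+2\delta}tu,\ \max_jX_j\le K^\delta tu\big)\le C\lambda K^5e^{-K^{2\delta}/C}.$$
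For $K$ large, this is at most $F(K^{100})/10$, which proves (8). ∎

### 5.2 Proof of Theorem 1.1

There are polynomially many choices of the origin and of the marked edge. By (4), it suffices to show that w.o.p., on the event $|\tau|=n+1$, we have $|D(\rho,o)-\mathbf cr|\le n^{3\varepsilon}\sqrt r$.

Cut $\tau$ at the stopping times $k_0=0$ and $k_{i+1}=k_i+m_i$, where
$$m_i=\max\big(1,\lfloor n^{-\varepsilon}\sqrt{Z_{k_i}}\rfloor\big).$$
By Lemma 4.2 and Proposition 5.1, w.o.p. every slab contributes an error at most $n^\varepsilon\sqrt{m_i}$, both for crossings and along the axis. This is trivial when $m_i=1$.

It remains to count the slabs. Each time $Z_{k_i}\in[y,2y)$, the tree dies within $\sqrt y$ levels with probability bounded below. After $O(n^\varepsilon)$ such times, $\sqrt y$ levels have elapsed. So w.o.p. there are at most $n^{2\varepsilon}$ such times for each dyadic $y$, and at most $n^{3\varepsilon}$ slabs in total.

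As $\sum_i m_i=r$, the Cauchy–Schwarz inequality bounds the total error by $n^{\varepsilon}\sqrt{n^{3\varepsilon}r}$. ∎

## 6 The variance in the half-plane

In this section $m$ is a power of $2$, and $w=m^{1.2}$.

**Proposition 6.1.** *We have*
$$\mathbb E[P_m-T_m^w]\le Cm^{0.47},\qquad 0\le\mathbb EP_m-\mathbf cm\le Cm^{0.47},$$
*and $\mathrm{Var}(P_m)/m$ converges to a finite limit $\sigma^2$.*

*Proof.* Apply Lemma 3.4 with $s=m^{0.501}$, $L=m^{0.8}$, $s'=m^{0.41}$ and $h=m^{0.45}$. By Proposition 5.1, $P_m-T_m^w\le Cm^{0.45}$ outside an event of probability $Cm^{-0.04}$. In any case, $P_m-T^w_m\le2E_m$, which is at most $m^{0.501}$ outside an event of superpolynomially small probability. The first bound follows.

Let $P'_m=P(\gamma_m,2m)$, which is an independent copy of $P_m$, and set $\Delta_m=P_m+P'_m-P_{2m}\ge0$. By Lemma 3.1(i) with $h=m^{0.6}$, a path achieving $P_{2m}$ visits level $m$ only in $[-w,w]$, except with probability $Cm^{-0.09}$. In that case $P_{2m}$ is at least the sum of the two corresponding copies of $T^w_m$. As above, we deduce that
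$$\mathbb E\Delta_m\le Cm^{0.47},\qquad\|\Delta_m\|_2\le Cm^{0.49}.$$

Now $\mathbb EP_m-\mathbf cm=\sum_{j\ge0}2^{-j-1}\mathbb E\Delta_{2^jm}$. Moreover, $\sqrt{\mathrm{Var}(P_m)/m}$ changes by at most $Cm^{-0.01}$ when $m$ doubles. ∎

**Proposition 6.2.** *We have $\sigma>0$.*

*Proof.* Let $\pi$ achieve $P_m$. We first show that $\pi$ is close to the axis at most places, and then that inserting a shortcut at such a place helps.

Set $L_0=m$, and let $L_{i+1}$ be the largest power of $2$ below $L_i^{0.9}$. Stop at the last $L_i$ larger than a large constant $R_0$, and call it $L_*$. It is bounded in terms of $R_0$.

The *piece* of height $L_0$ is $\pi$, stopped on reaching level $m$. Each piece of height $L_i$ is divided into its crossings of the slabs of height $L_{i+1}$. A piece of height $L$ is *fine* if it is $L^{0.6}$-direct and starts within $L^{1.5}$ sites of the axis. The first piece is fine with high probability.

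Consider a fine piece of height $L$, with subpieces of height $L'\asymp L^{0.9}$. Outside an event of probability $C/L$, its deficit is at most $L^{0.51}$. As in Lemma 3.3, all but $2L^{0.09}$ of its subpieces are then $4L^{0.51}$-direct. By Lemma 3.1(i) with $h=L'^{0.75}$, each subpiece but the first starts within $L'^{1.5}$ sites of the axis, except with probability $CL^{-0.075}$.

The expected proportion of pieces that are not fine thus increases by at most $CL^{-0.01}$ at each step. Hence, for at least half of the slabs $[a,a+L_*]$, the piece is fine with probability $1-o(1)$. Here and below, $o(1)$ refers to $R_0\to\infty$, uniformly in $m$.

Fix such a slab, and let $\Gamma$ be the segment of the axis between levels $a+L_*/4$ and $a+3L_*/4$. By Lemma 3.1(i), with probability $1-o(1)$ the piece passes within distance $L_*^{0.8}$ of both ends of $\Gamma$, and the portion in between has length at least $(\mathbf c/2-o(1))L_*$.

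Now modify $\mathcal L$. Group the edges of $\Gamma$ into consecutive pairs. Slit each pair $\gamma_k\gamma_{k+1}\gamma_{k+2}$, and insert a module whose inner edge joins $\gamma_k$ to $\gamma_{k+2}$. In the first-passage case, the new edges receive independent weights, those of the inner edges being conditioned to be at most $1.1\kappa$.

In the skeleton, this operation gives the module $(0,k)$ a new leftmost child and adds a pendant edge to its slot. The new child has no children, and its slot is a single edge. The operation is injective, and by (1) each insertion multiplies probabilities by $1/8$. So the modified half-plane is distributed as $\mathcal L$ conditioned on an event $\mathcal G_a$. This event depends only on the slab, and has probability at least some $p=p(R_0)>0$.

Let $\widetilde P_m$ be the new passage time. Rerouting $\pi$ between its first and last visits to $\Gamma$ shows that $\widetilde P_m\le P_m+L_*$ in all cases. On the likely event above, reroute it between its first and last visits to the $L_*^{0.8}$-neighborhood of $\Gamma$, using the new inner edges. This gives
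$$\widetilde P_m\le P_m-\big(\mathbf c-0.55\kappa-o(1)\big)L_*/2.$$

By (6), $\mathbf c>0.55\kappa$. So $\mathbb E[P_m\mid\mathcal G_a]\le\mathbb EP_m-1$ if $R_0$ is large. The conditional expectation of $P_m$ given this slab therefore has variance at least $p$. Since the slabs are independent, Bessel's inequality gives $\mathrm{Var}(P_m)\ge p\,m/(2L_*)$. ∎

## 7 Gaussian fluctuations in finite triangulations

We now prove Theorem 1.2. We work with $\tau$ conditioned on $|\tau|=n+1$, and call this law $\mathbb Q$. By (4), events that hold w.o.p. under $\mathbb P$ also do under $\mathbb Q$.

Set $R=n^{1/4}$, $\beta=10^{-4}$ and $\varepsilon=10^{-6}$. Let $m$ be a power of $2$ of order $R^{0.98}$, and let $\ell$ be a multiple of $m$ of order $R^{1-\beta}$. Set $w=m^{1.2}$ and $s=R^{0.501}$.

Let $\pi$ be a $D$-geodesic from $\rho$ to $o$. By (F1) and Theorem 1.1, w.o.p. $r\le R^{1.001}$ and $\pi$ is $s$-direct. By (F2), $r/R$ is tight in $(0,\infty)$.

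### 7.1 Two preliminary estimates

**Lemma 7.1.** *With $\mathbb Q$-probability tending to $1$, we have $Z_k\ge R^{1.99}$ for all $\ell\le k\le r-\ell$.*

*Proof.* Let $k_*$ be the first $k\ge\ell$ with $Z_k<R^{1.99}$. If $k_*\le r-\ell$, the forest below level $k_*$ contains the ball of radius $\ell/2$ around $o$. By (F1), its size is then at least $n^{1-2\beta}$ w.o.p.

By (F3) and (4), the $\mathbb Q$-probability of this situation is at most
$$Cn^{3\beta}\,\mathbb E[Z_{k_*}]\le Cn^{3\beta}R^{1.99}\ell^{-2}=CR^{14\beta-0.01}.\qquad∎$$

**Lemma 7.2.** *With $\mathbb Q$-probability tending to $1$, all visits of $\pi$ to level $\ell$ are within $w$ sites of the axis.*

*Proof.* Let $\mathcal A$ be the event that some $s$-direct crossing of $[0,2\ell]$ visits level $\ell$ farther from the axis. It depends only on the first $2\ell$ layers. We claim that $\mathbb P(\mathcal A)=o(\ell^{-2})$.

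Fix $\theta>0$. By Lemma 4.3(a) and (c), outside an event of probability $o(\ell^{-2})$, such a path visits level $\ell/2$ only within distance $\theta\ell$ of the axis. Now condition on the first $\ell/4$ layers, and use Lemma 3.1 with Remark 3.2.

- By (ii), these visits are within $\theta\ell^2$ sites of the axis.
- By (i), applied below level $\ell/2$ with $h=\sqrt w$, the visits to level $\ell$ are within $w$ sites of the axis.

On the event $r\ge2\ell$, these two steps fail with conditional probability at most $C\theta+o(1)$. Since $\mathbb P(r\ge\ell/4)\le C\ell^{-2}$, the claim follows.

By (F1), under $\mathbb Q$ the forest below level $2\ell$ has size at least $\delta n$, with probability close to $1$ if $\delta$ is small. By (F3) and (2), the $\mathbb Q$-probability that this holds together with $\mathcal A$ is at most
$$C_\delta\,\mathbb E[Z_{2\ell};\mathcal A]\le C_\delta\,\ell^{2/5}\,\mathbb P(\mathcal A)^{1/5}\longrightarrow0.\qquad∎$$

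### 7.2 Proof of Theorem 1.2

Let $J$ be the set of $j$ such that $[jm,(j+2)m]\subset[\ell,r-\ell]$. W.o.p., $|J|\le R^{0.021}$. For a site $x$ of level $jm$, we define three quantities in the sphere.

- $P_j(x)=P(x,(j+1)m)$.
- $T_j(x)$ is the minimal length of a crossing of $[jm,(j+1)m]$ starting within $w$ sites of $x$.
- $I_j(x)=1$ if some $s$-direct path in $[jm,(j+2)m]$, starting on level $jm$ within $w$ sites of $x$, visits level $(j+1)m$ more than $w$ sites away from the line from $x$. Otherwise $I_j(x)=0$.

**Averages over a level.** Under $\mathbb P$, suppose that $Z_{jm}=z\ge R^{1.99}$, and set $W=n^\varepsilon m^2$. By (3), w.o.p. every $x$ has barriers on both sides within $W$ sites. The three quantities then depend only on the $2W$ trees around $x$, and agree with their counterparts in $\mathcal L$. By Proposition 5.1, we may also truncate $P_j-\mathbf cm$ and $T_j-\mathbf cm$ at $n^\varepsilon\sqrt m$.

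Cut the level into arcs of between $W$ and $2W$ sites. Sums over arcs are independent when the arcs are separated by two others. By Bernstein's inequality, w.o.p. the average over $x$ of such a local quantity, bounded by $B$, is within $Bn^\varepsilon\sqrt{W/z}$ of its mean. For an indicator, the average is at most twice its mean, plus $n^\varepsilon W/z$.

We evaluate the means by Proposition 6.1 and Lemma 3.1(i), and we denote averages over $x$ by $\langle\cdot\rangle$. W.o.p., for all levels $jm$ with at least $R^{1.99}$ modules,
$$\begin{aligned}&|\langle P_j-\mathbf cm\rangle|+\langle P_j-T_j\rangle\le CR^{0.476},\qquad\langle I_j\rangle\le R^{-0.029},\\&\langle(P_j-\mathbf cm)^2\rangle=(\sigma^2+o(1))\,m,\qquad\max_x|P_j(x)-\mathbf cm|\le n^\varepsilon\sqrt m.\end{aligned}\tag{11}$$
The same holds under $\mathbb Q$. By Lemma 7.1, this covers all $j\in J$ with probability tending to $1$.

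**Rotations.** The probability, size and height of $\tau$ are unchanged if we cyclically shift the subtrees rooted on one level. So, under $\mathbb Q$, the site $\gamma_{jm}$ can be treated as a uniform site of its level.

By (11), with probability tending to $1$ we have $I_j(\gamma_{jm})=0$ for all $j\in J$. Starting from Lemma 7.2, we deduce by induction that all visits of $\pi$ to the levels $jm$, $j\in J$, are within $w$ sites of the axis.

Theorem 1.1 handles the two end regions, with an error $O(n^\varepsilon\sqrt\ell)=o(\sqrt R)$. Therefore
$$\sum_{j\in J}\big(T_j(\gamma_{jm})-\mathbf cm\big)-o(\sqrt R)\ \le\ D(\rho,o)-\mathbf cr\ \le\ \sum_{j\in J}\big(P_j(\gamma_{jm})-\mathbf cm\big)+o(\sqrt R).$$
By (11) and Markov's inequality, the two sums differ by $O(R^{0.497})$ in probability.

Finally, view $\tau$ as a sequence of forests, one for each slab $[jm,(j+1)m]$. Let $\mathcal F$ be the $\sigma$-field generated by these forests, each taken up to cyclic shifts. The law $\mathbb Q$ is invariant under shifting each forest separately. Given $\mathcal F$, the sites through which the axis enters the slabs are thus independent and uniform.

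Consequently, the variables $P_j(\gamma_{jm})-\mathbf cm$ are conditionally independent, and their conditional moments are the averages in (11). Their means add up to $o(\sqrt R)$, and their variances add up to $(\sigma^2+o(1))\,r$. Each of them is bounded by $n^\varepsilon\sqrt m=o(\sqrt R)$.

By Lindeberg's theorem, the conditional law of $(D(\rho,o)-\mathbf cr)/\sqrt r$ given $\mathcal F$ converges in probability to that of $\sigma\mathcal N$. Since $r=\vec d(o,\rho)$ is $\mathcal F$-measurable, and $\sigma>0$ by Proposition 6.2, the theorem follows. ∎

Note that our arguments rely mainly on (2), (3), the description of finite maps by one conditioned tree, and the convergence to the Brownian map. We therefore expect the same theorems for the triangulations of [CLG] and the quadrangulations of [Leh], although we have not written out these cases. It would also be interesting to obtain the joint fluctuations for several targets. They should be described by a Brownian motion indexed by the geodesic tree of the Brownian map.
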